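\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem,booktabs,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bJ}{\mathbf J}
\newcommand{\Hone}{\dot H^1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Impart}{Im}
\DeclareMathOperator{\Repart}{Re}
\DeclareMathOperator{\tr}{tr}
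\DeclareMathOperator{\Div}{div}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,label=\textup{(\roman*)}}
\allowdisplaybreaks[2]

\title[Classification at the kinetic threshold]{Dynamics at the kinetic energy threshold for the three-dimensional energy-critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom
\begin{abstract}
We classify the solutions of the focusing quintic nonlinear Schr\"odinger equation in $\dot H^1(\mathbb R^3)$ whose kinetic energy is asymptotically at most that of the ground state $W$. Such a solution scatters or coincides, up to symmetries, with $W$, $W^-$ or $W^+$. Nothing is assumed about its energy, mass or symmetry. We also show that a solution of any energy scatters if its $L^6$ norm stays uniformly below that of $W$. This settles the three-dimensional case of the kinetic energy conjecture formulated by Killip and Visan. The main new step is that long-time averages of the stress tensor of a compact solution are asymptotically convex combinations of matrices of rank at most one. This replaces the directional coercivity used in earlier work, which fails above the ground state energy.
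\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The equation and the ground state}
We study maximal-lifespan solutions $u:(T_-,T_+)\times\R^3\to\mathbb C$ of
\begin{equation}\label{eq:nls}
 i\partial_tu+\Delta u+|u|^4u=0,\qquad u(0)=u_0\in\Hone(\R^3).
\end{equation}
The flow preserves $E(v)=\frac12\|\nabla v\|_2^2-\frac16\|v\|_6^6$. We say that $u$ scatters forward if $T_+=\infty$ and $e^{-it\Delta}u(t)$ converges in $\Hone$ as $t\to\infty$.

The ground state $W(x)=(1+|x|^2/3)^{-1/2}$ solves $-\Delta W=W^5$. Writing $G=\|\nabla W\|_2^2=\|W\|_6^6$, we have $E(W)=G/3$ and the sharp Sobolev inequality \cite{Aubin,Talenti}
\begin{equation}\label{eq:sobolev}
 \|v\|_6\le G^{-1/3}\|\nabla v\|_2 .
\end{equation}
A \emph{symmetry} is a map $(\Tcal v)(x)=e^{i\theta}\lambda^{1/2}v(\lambda(x-x_0))$. Let $\Wcal$ be the orbit of $W$ under these maps, and let $d_\Wcal$ be the $\Hone$ distance to it. A \emph{symmetry transform} of a solution $v$ is a solution $\Tcal v(\lambda^2(t-t_0))$.

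Data with $E(u_0)<E(W)$ and $\|\nabla u_0\|_2<\|\nabla W\|_2$ scatter. This is due to Kenig and Merle \cite{KM} in the radial case. For general data it was proved by Killip and Visan \cite{KV} in dimensions $d\ge5$, by Dodson \cite{Dodson} for $d=4$, and by Su and Zhao \cite{SZ} for $d=3$; see also Chung and Han \cite{CH}.

At energy $E(W)$, Duyckaerts and Merle \cite{DM} found two solutions $W^\pm$ that converge to $W$ as $t\to\infty$, with $\pm(\|\nabla W^\pm\|_2-\|\nabla W\|_2)>0$. The solution $W^-$ scatters backward. Their radial classification was extended to general three-dimensional data with $\|\nabla u_0\|_2\le\|\nabla W\|_2$ by Chen and Wang \cite{CW}. For the upper branch, see \cite{MMYZZ}. Radial solutions with energy slightly above $E(W)$ were studied by Nakanishi and Roy \cite{NR}.

The nonradial three-dimensional theorems just quoted all require $E(u_0)\le E(W)$. The conjecture formulated in \cite[Section~1]{KV}, and proved there for $d\ge5$, has no such restriction. It asserts that $\sup_t\|\nabla u(t)\|_2<\|\nabla W\|_2$ alone implies a spacetime bound. This hypothesis allows any energy below $\frac32E(W)$.

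\subsection{Main results}
Our first theorem removes the energy hypothesis from the classification of \cite{CW}.

\begin{theorem}[Classification at the kinetic threshold]\label{thm:main}
Let $u$ be a maximal-lifespan solution of \eqref{eq:nls} with
\[
 \limsup_{t\to T_+}\|\nabla u(t)\|_2\le\|\nabla W\|_2 .
\]
Then $T_+=\infty$, and exactly one of the following holds:
\begin{enumerate}
\item $u$ scatters forward;
\item $u$ is a stationary element of $\Wcal$;
\item $u$ is a symmetry transform of $W^-$ or of $W^+$.
\end{enumerate}
\end{theorem}

The constant cannot be increased. Ortoleva and Perelman \cite{OP} constructed nonscattering solutions outside this list whose kinetic energy stays arbitrarily close to $G$.

Theorem~\ref{thm:main} comes from a criterion that applies at every energy. Set
\[
 \Lambda(v)=\sup_{\|\nabla\varphi\|_2=1}\int|v|^4|\varphi|^2\dd x,
\]
so that $\Lambda(v)\le1$ means $-\Delta-|v|^4\ge0$. We have $\Lambda(W)=1$, and \eqref{eq:sobolev} gives
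\begin{equation}\label{eq:Lambda}
 \Lambda(v)\le\Bigl(\frac{\|v\|_6}{\|W\|_6}\Bigr)^4\le\Bigl(\frac{\|\nabla v\|_2}{\|\nabla W\|_2}\Bigr)^4 .
\end{equation}

\begin{theorem}[Scattering criterion]\label{thm:criterion}
Let $u$ be a maximal-lifespan solution of \eqref{eq:nls}.
\begin{enumerate}
\item If $E(u)\le E_0$ and $\Lambda(u(t))\le\Lambda_0<1$ on an interval $I$, then
\[
 \int_I\int_{\R^3}|u|^{10}\dd x\dd t\le C(E_0,\Lambda_0).
\]
\item If $\limsup_{t\to T_+}\Lambda(u(t))\le1$ and $u$ does not scatter forward, then there are times $t_n\to T_+$ and symmetries $\Tcal_n$ such that $\Tcal_nu(t_n)\rightharpoonup W$ in $\Hone$.
\end{enumerate}
\end{theorem}

By \eqref{eq:Lambda}, part (i) contains the conjecture of \cite{KV} in dimension three. It also shows that
\begin{equation}\label{eq:L6}
 \limsup_{t\to T_+}\|u(t)\|_6<\|W\|_6\quad\Longrightarrow\quad u\text{ scatters forward}.
\end{equation}
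If the upper limit equals $\|W\|_6$, the convergence in (ii) is strong in $L^6$. Criteria of the form \eqref{eq:L6} were introduced by Duyckaerts and Roudenko \cite{DR}, with a radial assumption in the present case.

Finally, part of the threshold picture persists above both thresholds.

\begin{theorem}[Beyond the threshold]\label{thm:beyond}
For every $\delta>0$ there is $\eta>0$ such that the following hold for every maximal-lifespan solution $u$.
\begin{enumerate}
\item If $\limsup_{t\to T_+}\|\nabla u(t)\|_2^2\le G+\eta$, then either $u$ scatters forward or $\limsup_{t\to T_+}d_\Wcal(u(t))\le\delta$.
\item If $E(u_0)\le E(W)+\eta$ and $\|\nabla u_0\|_2^2\le G-\delta$, then $u$ scatters in at least one time direction.
\end{enumerate}
\end{theorem}

Table~\ref{tab} places these statements among the earlier ones. Theorem~\ref{thm:criterion} does not rely on the scattering theorems of \cite{SZ,CH} or on the classification of \cite{CW}. For Theorem~\ref{thm:main}, we show that a nonscattering solution must have energy $E(W)$ and then quote \cite{CW}.

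Some questions are left open. The convergence in Theorem~\ref{thm:criterion}(ii) is obtained only along a sequence of times, and the constant $\eta$ is not explicit. We do not prove the nonradial analogue of the blow-up part of \cite{NR}.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.2}
\caption{Scattering and classification in $\Hone(\R^3)$.}\label{tab}
\begin{tabular}{@{}lll@{}}
\toprule
Hypothesis&Radial data&General data\\
\midrule
$E<E(W)$, $\|\nabla u_0\|_2<\|\nabla W\|_2$&\cite{KM}&\cite{SZ,CH}\\
$E=E(W)$, $\|\nabla u_0\|_2\le\|\nabla W\|_2$&\cite{DM}&\cite{CW}\\
$\sup_t\|\nabla u(t)\|_2<\|\nabla W\|_2$&\cite{KM,KV}&Theorems~\ref{thm:main} and \ref{thm:criterion}\\
$\sup_t\|u(t)\|_6<\|W\|_6$&\cite{DR}&Theorem~\ref{thm:criterion}\\
$E$ slightly above $E(W)$&\cite{NR}&Theorem~\ref{thm:beyond} (scattering side)\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Outline of the proof}
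Concentration compactness reduces the problem to almost periodic solutions. In the interaction Morawetz identity of \cite{CKSTT}, the concentrated part of such a solution contributes $A:\bS(u(t))$. Here $A\ge0$ is an anisotropic weight generated by the surrounding mass, and
\[
 \bS(v)=\int\Repart(\nabla v\otimes\nabla\bar v)\dd x-\frac13\|v\|_6^6\,\Id
\]
is the total stress. Below the ground state energy $\bS>0$, which is the basis of \cite{SZ}. At that energy, \cite{CW} uses that the trace of $\bS$ on every plane is nonnegative. Above it both properties fail, even under a kinetic gap. For an example, take a multiple of $W(\lambda x_1,\lambda x_2,x_3)$, with $\lambda<1$ close to $1$ and gradient norm just below $\|\nabla W\|_2$.

We recover positivity by averaging in time. Over an interval of length $T$, the integrated stress density has size $T$ and divergence $o(T^{1/2})$. It is concentrated on balls whose squared radii sum to $O(T)$, however the center and the scale move. Such a set is too thin to carry a stress of rank two. Extreme long-time averages of $\bS$ therefore have rank at most one, and a positive trace makes them positive semidefinite.

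This step is inspired by Serre's use of divergence-free tensors \cite{Serre}. Its singular integral argument adapts an idea of De~Philippis and Rindler \cite{DPR}. For the related vanishing mass problem, see \cite{GR}.

Positivity now holds only up to a small error, so we need a Morawetz kernel with uniformly elliptic Hessian. Its gradient is unbounded. We compensate by subtracting from $u$ a free wave instead of its low-frequency part, which gives a smaller mass by a variant of the double Duhamel argument \cite{CKSTT,KV}. Neither a moving radius nor long-time Strichartz estimates are needed. From \cite{SZ} we take the scheme of freezing the weight on the core and absorbing the exterior by a weighted Sobolev inequality, and also the approach to the $L^5$ norm.

Section~\ref{sec:prelim} recalls known facts. Section~\ref{sec:stress} treats the averaged stress, and Section~\ref{sec:rigidity} proves rigidity. Theorem~\ref{thm:criterion} is proved in Section~\ref{sec:compactness}, and Theorems~\ref{thm:main} and \ref{thm:beyond} in Section~\ref{sec:classification}.

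\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and local theory}
We write
\[
 F(v)=|v|^4v,\qquad K(v)=\tr\bS(v)=\|\nabla v\|_2^2-\|v\|_6^6,\qquad S_I(u)=\int_I\int|u|^{10}\dd x\dd t .
\]
If $\Lambda(v)\le1$, then $K(v)\ge K(|v|)\ge0$ and $E(v)\ge\frac13\|\nabla v\|_2^2$. For matrices, $A:B=\tr(A^TB)$ and $A[\xi]=\xi\cdot A\xi$. The divergence of a matrix field is taken row by row. The usual Littlewood--Paley projections are $P_{\le M}$, $P_{>M}$ and $P_M$.

We use the Strichartz estimates \cite{KT}, and the local theory and stability theorem of \cite[Section~2]{KM}. Solutions belong to $C_t\Hone$ and have $\nabla u\in L^2_tL^6_x$ on compact intervals. Forward scattering is equivalent to $S_{[0,T_+)}(u)<\infty$. Extremizing sequences for \eqref{eq:sobolev} are compact up to symmetries \cite{Lions}, so
\begin{equation}\label{eq:lions}
 \|\nabla v_n\|_2^2\to G,\quad\|v_n\|_6^6\to G\quad\Longrightarrow\quad d_\Wcal(v_n)\to0 .
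\end{equation}

Put $\bP(\varphi)=2\Repart(\nabla\varphi\otimes\nabla\bar\varphi)-\frac12\Delta|\varphi|^2\,\Id$. If $(i\partial_t+\Delta)\varphi=-Y$, then
\begin{equation}\label{eq:laws}
\begin{aligned}
 \partial_t|\varphi|^2+2\Div\Impart(\bar\varphi\nabla\varphi)&=-2\Impart(\bar\varphi Y),\\
 \partial_t\Impart(\bar\varphi\nabla\varphi)+\Div\bP(\varphi)&=\nabla\Repart(\bar\varphi Y)-2\Repart(\bar Y\nabla\varphi).
\end{aligned}
\end{equation}

The following result is needed only in Section~\ref{sec:classification}.

\begin{proposition}[Chen--Wang]\label{prop:CW}
Let $u$ be a maximal-lifespan solution with $E(u)=E(W)$.
\begin{enumerate}
\item If $\|\nabla u_0\|_2\le\|\nabla W\|_2$, then $u$ scatters in both directions, or lies in $\Wcal$, or is a symmetry transform of $W^-$ or $\overline{W^-(-t)}$.
\item If $d_\Wcal(u(t))\to0$ as $t\to T_+$, then $u$ lies in $\Wcal$ or is a symmetry transform of $W^-$ or $W^+$.
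\end{enumerate}
\end{proposition}

Part (i) is \cite[Theorem~1.1]{CW}. For (ii), Lemmas~5.3 and 5.4 of \cite{CW} involve no kinetic sign and keep the scale of $u$ in a compact subset of $(0,\infty)$. Hence $T_+=\infty$. The proof of \cite[Proposition~6.2]{CW} then gives the claim, since it uses the kinetic sign only to discard $\Wcal$ and $W^+$. See also \cite[Section~3]{MMYZZ}.

\subsection{Profiles and compact normalized orbits}
Let $u_n$ be solutions with $u_n(0)$ bounded in $\Hone$. By \cite{Keraani}, along a subsequence,
\begin{equation}\label{eq:profiles}
 u_n(0)=\sum_{j\le J}\Tcal_n^je^{i\sigma_n^j\Delta}\phi^j+w_n^J .
\end{equation}
The parameters are asymptotically orthogonal, and either $\sigma_n^j=0$ or $\sigma_n^j\to\pm\infty$. The profile $\phi^j$ is the weak limit of $e^{-i\sigma_n^j\Delta}(\Tcal_n^j)^{-1}u_n(0)$. The quantities $\|w_n^J\|_6$ and $\|e^{it\Delta}w_n^J\|_{L^{10}_{t,x}}$ vanish as $n\to\infty$ and then $J\to\infty$. Both $E$ and $\|\nabla\cdot\|_2^2$ decouple.

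Let $U^j$ be the nonlinear profiles, and let $U_n^j$ be their symmetry transforms corresponding to \eqref{eq:profiles}. If $\limsup_nS_{[0,\theta_n]}(U_n^j)<\infty$ for every $j$, then
\begin{equation}\label{eq:approx}
 \limsup_nS_{[0,\theta_n]}(u_n)<\infty,\qquad
 \lim_{J\to\infty}\limsup_nS_{[0,\theta_n]}\Bigl(u_n-\sum_{j\le J}U_n^j\Bigr)=0 ;
\end{equation}
see \cite[Section~3]{KV} and \cite{DKM}.

A maximal-lifespan solution is \emph{almost periodic} if, for some scale $\ell(t)>0$ and center $x(t)$, the set
\[
 \Kcal=\overline{\{\ell(t)^{1/2}u(t,x(t)+\ell(t)\,\cdot):T_-<t<T_+\}}
\]
is compact in $\Hone$. For $u\ne0$ we have $0\notin\Kcal$, and the following facts hold.
\begin{enumerate}[label=(A\arabic*)]
\item The solution is global, and so are the solutions with data in $\Kcal$, which are again almost periodic \cite[Lemma~2.2]{CW}. Moreover, $e^{-is\Delta}u(s)\rightharpoonup0$ as $s\to\pm\infty$ \cite[Lemma~3.4]{CW}.
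\item By local constancy \cite[Section~5]{KVnotes} and linear interpolation, we may take $\ell$ and $x$ locally Lipschitz with $|\ell'|+|x'|\lesssim\ell^{-1}$.
\item Some limit of normalized time translates of $u$ or of $\overline{u(-t)}$ is, after rescaling, a nonzero almost periodic solution with $\ell\le1$ on $\R$ \cite[Lemma~3.9]{CW}.
\end{enumerate}
The arguments for (A1) and (A3) go back to \cite{KV} and involve no energy threshold.

The rescaled length of a compact interval is $\tau(I)=\int_I\ell^{-2}\dd t$. By (A2), if $1\le m\le\tau(J)\le2m$, then
\begin{equation}\label{eq:window}
 e^{-Cm}\le\frac{|J|}{\ell(t)^2}\le e^{Cm},\qquad|x(t)-x(s)|\le e^{Cm}|J|^{1/2}\qquad(s,t\in J).
\end{equation}

\begin{lemma}\label{lem:long}
For a nonzero almost periodic solution, $|I|^{-1}\sup_I\ell^2\to0$ uniformly as $\tau(I)\to\infty$.
\end{lemma}
\begin{proof}
Suppose that $\tau(I_n)\to\infty$ and $|I_n|\le C\ell(t_n)^2$ for some $t_n\in I_n$. Normalize $u$ at $t_n$. By (A1) and stability, a subsequence converges in $C([-C,C];\Hone)$ to a nonzero solution. Compactness of $\Kcal$ then gives $\ell\gtrsim\ell(t_n)$ on $I_n$. Thus $\tau(I_n)$ is bounded, a contradiction.
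\end{proof}

\section{The averaged stress tensor}\label{sec:stress}

This section shows that $\bS$ is almost nonnegative on average whenever its trace is positive. No assumption on $\Lambda$ is made here.

\subsection{Almost divergence-free fields on thin sets}

\begin{lemma}\label{lem:thin}
Let $A$ be a real symmetric $3\times3$ matrix. Suppose that $\Sigma_n=\Xi_n+\sum_ib_{n,i}$ in $L^1(\R^3;\R^{3\times3})$, where the sums are finite and $b_{n,i}$ is supported in a ball of radius $r_{n,i}>0$. Assume that
\begin{gather*}
 \int b_{n,i}=\alpha_{n,i}A,\qquad\|b_{n,i}\|_1\le C\alpha_{n,i},\qquad\sum_i\alpha_{n,i}=1,\\
 \|\Xi_n\|_1\to0,\qquad\Bigl(\sum_ir_{n,i}^2\Bigr)^{1/2}\|\Div\Sigma_n\|_1\to0 .
\end{gather*}
Then $A$ has rank at most one.
\end{lemma}

\begin{proof}
Otherwise, after a rotation, $A=\operatorname{diag}(a_1,a_2,a_3)$ with $a_1a_2\ne0$. Keep the upper left $2\times2$ block of each field and integrate in $x_3$. This yields fields on $\R^2$ that satisfy the same hypotheses with $A=\operatorname{diag}(a_1,a_2)$. After a dilation preserving the $L^1$ norm, we have
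\begin{equation}\label{eq:thin}
 \|\Div\Sigma_n\|_1\lesssim1,\qquad\sum_ir_i^2\to0 .
\end{equation}
We drop the index $n$ on $b_i,\alpha_i,r_i$, and we denote the centers of the discs by $y_i$.

\emph{Step 1: localization.} Let $(\chi_z)_{z\in\mathbb Z^2}$ be a smooth partition of unity consisting of translates of one nonnegative bump. Set
\[
 \alpha(z)=\sum_i\alpha_i\chi_z(y_i),\qquad
 e(z)=\|\chi_z\Xi_n\|_1+\sum_i\|(\chi_z-\chi_z(y_i))b_i\|_1 .
\]
Then $\sum_z\alpha(z)=1$, $\sum_z\|\Div(\chi_z\Sigma_n)\|_1\lesssim1$, and $\sum_ze(z)\le\eps_n$ for some positive $\eps_n\to0$. So there is $z$ with $\alpha(z)>0$ and
\[
 \eps_n^{-1}e(z)+\|\Div(\chi_z\Sigma_n)\|_1\lesssim\alpha(z).
\]
Replace $\Sigma_n$ by $\chi_z\Sigma_n/\alpha(z)$ and $b_i$ by $\chi_z(y_i)b_i/\alpha(z)$. Then translate, and mollify at a scale below $\min_ir_i$. The hypotheses and \eqref{eq:thin} persist, and all the fields are now smooth and supported in a fixed disc.

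\emph{Step 2: a singular integral.} Define
\[
 \mathcal R\Sigma=\sum_{k,l=1}^2a_k^{-1}\partial_k\partial_l\Delta^{-1}\Sigma_{kl}.
\]
The function $\mathcal R\Sigma_n$ is the convolution of $\Div\Sigma_n$ with a fixed kernel that is homogeneous of degree $-1$. By \eqref{eq:thin}, the sequence $\mathcal R\Sigma_n$ is precompact in $L^1_{\rm loc}$.

We claim that it tends to zero in measure. For $\mathcal R\Xi_n$, this follows from the weak $(1,1)$ inequality. Next, $\mathcal R(A\delta_{y_i})=\delta_{y_i}$ vanishes away from $y_i$. Since $b_i-\alpha_iA\delta_{y_i}$ has mean zero,
\[
 |\mathcal Rb_i(y)|\lesssim\alpha_ir_i|y-y_i|^{-3}\qquad(|y-y_i|\ge2r_i).
\]
Choose $L_n\to\infty$ with $L_n^2\sum_ir_i^2\to0$. The discs $B(y_i,L_nr_i)$ have total area $o(1)$, and outside their union $\sum_i\mathcal Rb_i$ has $L^1$ norm $O(L_n^{-1})$. This proves the claim. Hence $\mathcal R\Sigma_n\to0$ in $L^1_{\rm loc}$.

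On the other hand, let $\varphi\in C_c^\infty$ equal one on the fixed disc. The functions $\partial_k\partial_l\Delta^{-1}\varphi$ are bounded and Lipschitz, so
\[
 \int\varphi\,\mathcal R\Sigma_n=\sum_i\alpha_i\varphi(y_i)+o(1)=1+o(1).
\]
This is a contradiction.
\end{proof}

\subsection{An integrable stress density}
The term $\Delta|u|^2$ in \eqref{eq:laws} need not be integrable. We avoid it by summing the momentum laws of the dyadic pieces of $u$. Let $Q_N$, $N\in2^{\mathbb Z}$, be the multiplier with symbol $q_N(\xi)=q(\xi/N)$. Here $q$ is real, even, smooth and supported in $\{\frac12\le|\xi|\le2\}$, and $\sum_Nq_N^2=1$ off the origin. Put $v_N=Q_Nv$ and
\[
 \bJ(v)=\sum_{N>1}\Impart(\bar v_N\nabla v_N),\qquad v_{\rm lo}=\sum_{N\le1}Q_N^2v .
\]

\begin{lemma}\label{lem:density}
There is a continuous map $v\mapsto(\bT_N(v))_N$ from $\Hone$ to $\ell^1(L^1(\R^3;\R^{3\times3}))$ with the following properties. It commutes with translations, and
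\[
 \bT_N(\lambda^{1/2}v(\lambda\,\cdot))=\lambda^3\bT_{N/\lambda}(v)(\lambda\,\cdot)\qquad(\lambda\in2^{\mathbb Z}).
\]
The field $\bT(v)=\sum_N\bT_N(v)+\frac13|v|^6\,\Id$ has integral $2\bS(v)$. Finally, every solution of \eqref{eq:nls} satisfies
\begin{equation}\label{eq:paralaw}
 \partial_t\bJ(u)+\Div\Bigl(\bT(u)-\sum_{N\le1}\bT_N(u)\Bigr)=2\Repart\bigl(\overline{F(u)}\,\nabla u_{\rm lo}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $k_N$ be the kernel of $Q_N$, and set
\[
 B_N(Y,\varphi)(x)=-\int_0^1\!\!\int y\,k_N(y)\,Y(x-(1-\theta)y)\,\varphi(x+\theta y)\dd y\dd\theta .
\]
Because $k_N$ is even,
\begin{equation}\label{eq:comm}
 (Q_NY)\varphi-YQ_N\varphi=\Div B_N(Y,\varphi),\qquad\|B_N(Y,\varphi)\|_1\lesssim N^{-1}\|Y\|_p\|\varphi\|_{p'} .
\end{equation}
Define
\[
 \bT_N(v)=\bP(v_N)-\Repart\bigl(\bar v_NQ_NF(v)\bigr)\Id+2\Repart B_N\bigl(\overline{F(v)},\nabla v_N\bigr),
\]
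where the $k$th row of the last matrix is formed with $\partial_kv_N$. The translation and scaling properties are clear.

For continuity, it suffices to bound each term in $\ell^1(L^1)$ as a bilinear map of $(v,v)$ or of $(F(v),v)$, with $F(v)\in L^{6/5}$. For the first two terms, use Bernstein, Cauchy--Schwarz and $L^{6/5}\subset\dot H^{-1}$. For the third, let $\|Y\|_{6/5}=1$. Split $Y=Y_N^\flat+Y_N^\sharp$ according to whether $|Y|\le N^{5/2}$ or not. Summing geometric series gives
\[
 \sum_NN^{-2}\|Y_N^\flat\|_2^2+\sum_NN^{1/2}\|Y_N^\sharp\|_1\lesssim1 .
\]
Therefore, by \eqref{eq:comm} with $p=2$ and $p=1$,
\[
 \sum_N\|B_N(Y,\nabla v_N)\|_1\lesssim\sum_N\bigl(N^{-1}\|Y_N^\flat\|_2+N^{1/2}\|Y_N^\sharp\|_1\bigr)\|\nabla v_N\|_2\lesssim\|\nabla v\|_2 .
\]

The integral of $B_N(Y,\partial_kv_N)$ is a constant times the pairing of $Y$ with $(q_N\nabla q_N)(D)\partial_kv$. These pairings sum to zero, since $\sum_Nq_N^2$ is constant. Plancherel's theorem for the other terms gives $\int\bT(v)=2\bS(v)$.

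To obtain \eqref{eq:paralaw}, apply \eqref{eq:laws} to $u_N$ and use \eqref{eq:comm}:
\[
 \partial_t\Impart(\bar u_N\nabla u_N)+\Div\bT_N(u)=-2\Repart\bigl(\overline{F(u)}\,\nabla Q_N^2u\bigr).
\]
Sum over $N>1$. The right side converges in $L^1_{t,x}$ on compact time intervals because $\nabla u\in L^2_tL^6_x$. It remains to note that $2\Repart(\overline{F(u)}\nabla u)=\frac13\nabla|u|^6$.
\end{proof}

\subsection{Long-time averages}
Write $\overline\bS(I)=|I|^{-1}\int_I\bS(u(t))\dd t$.

\begin{proposition}\label{prop:average}
Let $u$ be almost periodic, with $K(u(t))\ge\kappa>0$ for all $t$. For every $\delta>0$ there is $m\ge1$ such that $\overline\bS(I)\ge-\delta\,\Id$ whenever $\tau(I)\ge m$.
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the compact set of all limits of $\overline\bS(I_n)$ with $\tau(I_n)\to\infty$. We must show that its elements are positive semidefinite. They have trace at least $\kappa$. It is therefore enough to prove that each extreme point $A$ of the convex hull of $\mathcal S$ has rank at most one. Such a point belongs to $\mathcal S$, so choose $I_n$ with $\tau(I_n)\to\infty$ and $\overline\bS(I_n)\to A$.

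\emph{Step 1: the divergence.} After a dyadic rescaling depending on $n$, we may assume $1\le|I_n|<4$. Lemma~\ref{lem:long} gives $\sup_{I_n}\ell\to0$. The dilates of $\Kcal$ by factors in $[1,2]$ form a compact set. Hence, by Lemma~\ref{lem:density} and Bernstein's inequality,
\[
 \sup_{I_n}\Bigl(\|\bJ(u)\|_1+\|\nabla u_{\rm lo}\|_6+\sum_{N\le1}\|\bT_N(u)\|_1\Bigr)\to0 .
\]
For the same reason,
\begin{equation}\label{eq:tight}
 \sup_t\int_{|x-x(t)|>L\ell(t)}|\bT(u(t))|\dd x\to0\qquad(L\to\infty).
\end{equation}
Put
\[
 \Sigma_n=\frac1{2|I_n|}\int_{I_n}\Bigl(\bT(u)-\sum_{N\le1}\bT_N(u)\Bigr)\dd t .
\]
Since $F(u)$ is bounded in $L^{6/5}$, \eqref{eq:paralaw} yields $p_n:=\|\Div\Sigma_n\|_1\to0$.

\emph{Step 2: subdivision.} Let $m_n\to\infty$ so slowly that $m_n\le\tau(I_n)$ and $e^{m_n^2}p_n\to0$. Partition $I_n$ into intervals $J$ with $m_n\le\tau(J)\le2m_n$, and put $\alpha_J=|J|/|I_n|$. The probability measures $\sum_J\alpha_J\delta_{\overline\bS(J)}$ have barycenters tending to $A$. Their weak limits are supported in $\mathcal S$. As $A$ is extreme, every such limit equals $\delta_A$. Thus
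\begin{equation}\label{eq:extreme}
 \sum_J\alpha_J|\overline\bS(J)-A|\to0 .
\end{equation}

By \eqref{eq:window}, there is a ball $B_J$ of radius $r_J\le e^{Cm_n}|J|^{1/2}$ that contains $B(x(t),m_n\ell(t))$ for all $t\in J$. In particular, $(\sum_Jr_J^2)^{1/2}p_n\to0$. Set
\[
 b_J^0=\frac{\mathbf 1_{B_J}}{2|I_n|}\int_J\bT(u)\dd t .
\]
By \eqref{eq:tight} and \eqref{eq:extreme}, both $\|\Sigma_n-\sum_Jb_J^0\|_1$ and $\sum_J|\int b_J^0-\alpha_JA|$ tend to zero. Add a constant matrix times $\mathbf 1_{B_J}$ to $b_J^0$ so that its integral becomes $\alpha_JA$. The resulting fields satisfy the hypotheses of Lemma~\ref{lem:thin}, and so $A$ has rank at most one.
\end{proof}

\section{Rigidity away from the ground state}\label{sec:rigidity}

\begin{theorem}\label{thm:rigidity}
Let $u$ be a nonzero almost periodic solution with $\Lambda(u(t))\le1$ for all $t$. Then $\Kcal$ meets $\Wcal$.
\end{theorem}

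Throughout this section we assume that $\Kcal\cap\Wcal=\emptyset$, and we derive a contradiction. The hypotheses are preserved by symmetries, by conjugation and by limits in $\Kcal$. By (A3) we may therefore suppose that $\ell\le1$ on $\R$.

\subsection{Coercivity near the center}
For $v\in\Hone$, let $U_v=\Impart(\bar v\nabla v)/|v|$, with $U_v=0$ where $v=0$. Then
\begin{equation}\label{eq:polar}
 \Repart(\nabla v\otimes\nabla\bar v)=\nabla|v|\otimes\nabla|v|+U_v\otimes U_v .
\end{equation}
Put
\[
 \Vcal_L(v)=\inf_{\xi\in\R^3}\int_{|x|<L}\bigl|U_v-\xi|v|\bigr|^2\dd x .
\]

\begin{lemma}\label{lem:near}
There are $L_0\ge1$, $a\in(0,\frac14)$ and $\kappa,\theta_0,c_0>0$ with the following properties. Every $v\in\Kcal$ satisfies $K(v)\ge\kappa$ and $\|v\|_{L^2(|x|<L_0)}\ge\kappa$. If in addition $h,g\in\Hone$, $g\ge0$ and $\|\nabla(h-v)\|_2+\|g-|v|\|_6\le\theta_0$, then for almost every $y$,
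\begin{equation}\label{eq:near}
 \int\Bigl(\frac{1-a}{3-a}|\nabla g|^2-\frac13|v|^4g^2\Bigr)\frac{\dd x}{|x-y|^a}+\frac{\Vcal_{L_0}(h)}{8(|y|+L_0)^a}\ge\frac{c_0}{\max\{|y|,1\}^a}.
\end{equation}
\end{lemma}

\begin{proof}
Let $v\in\Kcal$, so that $K(|v|)\ge0$. We claim that $K(|v|)+\Vcal_L(v)>0$ for large $L$. Suppose that $K(|v|)=0$. Then $|v|$ minimizes the nonnegative quadratic form of $-\Delta-|v|^4$, so $-\Delta|v|=|v|^5$. By \cite{CGS}, $|v|\in\Wcal$. If also $\Vcal_L(v)=0$ for all $L$, then $U_v=\xi|v|$ for a single vector $\xi$. Since $U_v\in L^2$ and $W\notin L^2$, we get $\xi=0$. Thus $v\in\Wcal$, which is excluded. This proves the claim.

The functional $\Vcal_L$ is nondecreasing in $L$. It is continuous on $\Hone$ at every function that does not vanish identically on $\{|x|<L\}$. By compactness, there are $L_0$ and $\kappa$ such that
\[
 K(v)\ge K(|v|)+\Vcal_{L_0}(v)\ge\kappa,\qquad\|v\|_{L^2(|x|<L_0)}\ge\kappa\qquad(v\in\Kcal).
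\]

We prove \eqref{eq:near} for every $y$ at which the gradient term is finite. Suppose that it fails along sequences $a_n,\theta_n,c_n\to0$, $v_n\to v$, $h_n$, $g_n$, $y_n$. Put
\[
 d_n=\max\{|y_n|,1\},\qquad\varphi_n=(d_n/|x-y_n|)^{a_n/2}g_n .
\]
Along a subsequence, $\varphi_n\to|v|$ almost everywhere. Hardy's inequality gives
\[
 d_n^{a_n}\int|x-y_n|^{-a_n}|\nabla g_n|^2\ge(1-a_n)^2\|\nabla\varphi_n\|_2^2 .
\]
Multiplying the failed inequality by $d_n^{a_n}$, we obtain
\[
 \frac13\Bigl((1-a_n)^3\|\nabla\varphi_n\|_2^2-\int|v_n|^4\varphi_n^2\Bigr)+\frac18\Vcal_{L_0}(v)\le o(1).
\]
If $\|\nabla\varphi_n\|_2\to\infty$ along a subsequence, then $\varphi_n/\|\nabla\varphi_n\|_2\rightharpoonup0$. The potential term is then $o(\|\nabla\varphi_n\|_2^2)$, which is impossible. Otherwise $\varphi_n\rightharpoonup|v|$ in $\Hone$, and the potential term converges to $\|v\|_6^6$. This gives $\frac13K(|v|)+\frac18\Vcal_{L_0}(v)\le0$, again a contradiction.
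\end{proof}

These constants are now fixed.

\subsection{Static interaction coercivity}
Set $\beta=1-a/4$. For $R\ge1$ define
\[
 w(r)=\min\{r^{-a},R^{\beta-a}r^{-\beta}\},\qquad X(z)=\frac z{|z|^3}\int_0^{|z|}w(s)s^2\dd s,\qquad H=DX .
\]
We write $w(z)=w(|z|)$. This function is superharmonic, being the minimum of two superharmonic functions, and $\tr H=w$.

The tangential eigenvalue of $H$ is $\psi=|X|/|z|$, and the radial one is $w-2\psi$. Since $r^aw$ is nonincreasing and $r^\beta w$ is nondecreasing, $w/(3-a)\le\psi\le w/(3-\beta)$. Consequently,
\begin{equation}\label{eq:H}
 H\ge\frac a{12}w\,\Id,\qquad|\nabla H|\lesssim\frac w{|z|},\qquad H\ge\frac{1-a}{3-a}|z|^{-a}\Id\quad\text{for }|z|\le R .
\end{equation}
The inequality $\Div(wz/|z|^2)\ge(1-\beta)w/|z|^2$ gives the weighted Hardy inequality $\int w|z|^{-2}g^2\lesssim_a\int w|\nabla g|^2$. By Sobolev embedding, uniformly in $R$,
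\begin{equation}\label{eq:wsob}
 \|w^{1/2}g\|_6^2\lesssim_a\int w|\nabla g|^2 .
\end{equation}

Fix a time $t$ and $h\in H^1$. With $\rho=|h|^2$ and $j=\Impart(\bar h\nabla h)$, define
\begin{align*}
 \Bcal={}&\iint H(x-y):\bigl[\rho(y)\Repart(\nabla h\otimes\nabla\bar h)(x)-j(x)\otimes j(y)\bigr]\dd x\dd y\\
 &-\frac13\iint w(x-y)|u(t,x)|^4\rho(x)\rho(y)\dd x\dd y .
\end{align*}
Let $0\le\zeta\le1$ be smooth and radial, with $\zeta=0$ for $|z|\le R/4$, $\zeta=1$ for $|z|\ge R/2$, and $|\nabla\zeta|\lesssim R^{-1}$. Put
\[
 A=\int(\zeta H)(y-x(t))\rho(y)\dd y,\qquad\Phi=\int w\bigl(\max\{|y-x(t)|,\ell(t)\}\bigr)\rho(y)\dd y .
\]

\begin{proposition}\label{prop:static}
For every $\eps>0$ there are $\theta>0$ and $R_\eps$ such that, if $R\ge R_\eps$ and $\|\nabla(h-u(t))\|_2\le\theta$, then
\[
 \Bcal\ge c_0(\Phi-\tr A)+A:\bS(u(t))-\eps\Phi,\qquad\Phi\gtrsim\ell(t)^{2-a}.
\]
The implicit constant depends only on $\Kcal$.
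\end{proposition}

\begin{proof}
Translate so that $x(t)=0$, and omit $t$. Given a small $\theta>0$, choose $L\ge L_0$, independent of $t$, such that
\[
 \|\nabla u\|_{L^2(|x|>L\ell)}+\|u\|_{L^6(|x|>L\ell)}\le\theta .
\]
Assume $R\ge16L$. Implicit constants below do not depend on $\theta,L,R$. Put
\[
 D_0=B(0,L_0\ell),\qquad D=B(0,L\ell),\qquad\omega(y)=w(\max\{|y|,\ell\}).
\]
Lemma~\ref{lem:near} gives $\int_{D_0}\rho\gtrsim\ell^2$ for small $\theta$. Hence $\Phi\gtrsim\ell^{2-a}\ge\ell^2$.

\emph{Step 1: modulus and phase.} We use the bilinear decomposition of \cite{PV}. Write $U=U_h$ and
\begin{gather*}
 \Ecal_y(g)=\int\Bigl(H(x-y)[\nabla g]-\frac13w(x-y)|u|^4g^2\Bigr)\dd x,\\
 \Theta(x,y)=H(x-y)\bigl[\,|h(y)|U(x)-|h(x)|U(y)\bigr].
\end{gather*}
By \eqref{eq:polar},
\[
 \Bcal=\int\Ecal_y(|h|)\rho(y)\dd y+\frac12\iint\Theta .
\]
The function $\Theta$ is symmetric and nonnegative, and $\zeta$ vanishes on $D$. Therefore
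\begin{equation}\label{eq:Theta}
 \frac12\iint\Theta\ge\int\zeta(y)\int_D\Theta\dd x\dd y+\frac12\int(1-\zeta(y))\int_{D_0}\Theta\dd x\dd y .
\end{equation}

\emph{Step 2: the exterior.} Take smooth functions $\chi_1,\chi_2\ge0$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ on $D$, $\chi_1=0$ outside $2D$, and $|\nabla\chi_i|\lesssim(L\ell)^{-1}$. For $g_i=\chi_i|h|$,
\[
 \Ecal_y(|h|)=\Ecal_y(g_1)+\Ecal_y(g_2)-\sum_i\int H(x-y)[\nabla\chi_i]\,\rho(x)\dd x .
\]
The last sum is at most
\[
 C(L\ell)^{-2}\|w(\cdot-y)\|_{L^{3/2}(2D)}\|h\|_{L^6(D^c)}^2\lesssim\theta^2\omega(y).
\]
By \eqref{eq:H}, \eqref{eq:wsob} and H\"older's inequality, $\Ecal_y(g_2)\ge0$ for small $\theta$. Thus
\begin{equation}\label{eq:IMS}
 \Ecal_y(|h|)\ge\Ecal_y(g_1)-C\theta^2\omega(y).
\end{equation}

\emph{Step 3: nearby mass.} Suppose that $|y|\le R/2$. For $x\in2D$ we have $|x-y|\le R$, so the last bound in \eqref{eq:H} applies. Note that $(1-a)/(3-a)\ge\frac14$ and $\|g_1-|u|\|_6\lesssim\theta$. We apply \eqref{eq:near}, rescaled by $\ell$. In the definition of $\Vcal_{L_0}$ we take $\xi=U(y)/|h(y)|$ when $h(y)\ne0$. This gives
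\begin{equation}\label{eq:neary}
 \rho(y)\Ecal_y(g_1)+\frac12\int_{D_0}\Theta\dd x\ge c_0\omega(y)\rho(y).
\end{equation}

\emph{Step 4: distant mass.} Suppose that $|y|\ge R/4$. For $x\in2D$, we have $H(x-y)=H(y)+O(Lw(y)/R)$. Using \eqref{eq:polar}, the choice of $L$, and $\tr H=w$, we find
\begin{equation}\label{eq:fary}
 \Ecal_y(g_1)+\int_DH(x-y)[U(x)]\dd x=H(y):\bS(u)+O\bigl((\theta+L/R)w(y)\bigr).
\end{equation}
For $x\in D$ we also have
\[
 \Theta(x,y)\ge\rho(y)H(x-y)[U(x)]-Cw(y)|j(x)||j(y)|.
\]
By Cauchy--Schwarz, the cross term contributes at most
\[
 C\int_D|j|\,\int\zeta w|j|\lesssim L\ell\cdot R^{-a/2}\Phi^{1/2}\lesssim LR^{-a/2}\Phi .
\]

Integrate \eqref{eq:neary} against $1-\zeta$ and \eqref{eq:fary} against $\zeta\rho$. Since $\int(1-\zeta)\omega\rho=\Phi-\tr A$, the bounds \eqref{eq:Theta} and \eqref{eq:IMS} give
\[
 \Bcal\ge c_0(\Phi-\tr A)+A:\bS(u)-C(\theta+LR^{-a/2})\Phi .
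\]
Choose $\theta$ small, and then $R_\eps$ large.
\end{proof}

\subsection{Low-frequency estimates}
Let $f(t)=\|F(u(t))\|_1=\|u(t)\|_5^5$ and $p=4-2a$. Define
\begin{equation}\label{eq:Gamma}
 Z(T)=\sup_{|I|=T}\int_I\ell^{2-a}\dd t,\qquad\Gamma(T)=T^{1/2}\Bigl(\frac{Z(T)}T\Bigr)^{2/p}.
\end{equation}
Then $\Gamma(T)\le T^{1/2}$ and $Z(T)=T^{a/2}\Gamma(T)^{2-a}$. Let $\mathfrak M$ be the Hardy--Littlewood maximal operator in time.

The boundedness of $f$ in the next lemma is \cite[Lemma~3.1]{SZ}. We include a short proof, which follows the recurrence method of \cite[Section~6]{KV}.

\begin{lemma}\label{lem:f}
The function $f$ is bounded. Moreover, uniformly in $T>0$,
\[
 \sup_{|I|=T}\int_I\bigl(f^p+(\mathfrak Mf)^p\bigr)\dd t\lesssim Z(T).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: boundedness.} For dyadic $M$, put
\[
 \alpha(M)=M^{-1/2}\sup_t\|P_Mu\|_\infty,\qquad\eta(M)=\sup_t\|\nabla P_{\le2M}u\|_2 .
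\]
Then $\alpha\lesssim\eta\lesssim1$. Since $\ell\le1$, we have $\eta(M)\to0$ as $M\to0$. Interpolation gives $\|P_Mu\|_5\lesssim M^{-1/10}\alpha(M)^{3/5}$.

By (A1), $u(t)=i\int_{-\infty}^te^{i(t-s)\Delta}F(u(s))\dd s$ as a weak limit. Since $\int_0^\infty\min\{M^3,s^{-3/2}\}\dd s\sim M$, the dispersive estimate yields
\[
 \alpha(M)\lesssim M^{1/2}\sup_t\|P_MF(u)\|_1 .
\]
Write $F(u)=[F(u)-F(P_{\le M}u)]+F(P_{\le M}u)$, and put one derivative on the last term. This gives
\begin{align*}
 \|P_MF(u)\|_1&\lesssim\|P_{>M}u\|_5^5+\bigl(\|P_{>M}u\|_2+M^{-1}\|\nabla u\|_2\bigr)\|P_{\le M}u\|_8^4\\
 &\lesssim\|P_{>M}u\|_5^5+M^{-1}\eta(M)^3\|P_{\le M}u\|_\infty .
\end{align*}
It follows that
\[
 \alpha(M)\lesssim\Bigl(\sum_{N>M}\bigl(\tfrac MN\bigr)^{1/10}\alpha(N)^{3/5}\Bigr)^5+\eta(M)^3\sum_{N\le M}\bigl(\tfrac NM\bigr)^{1/2}\alpha(N).
\]
For $\sigma>0$, the quantity $Y_\sigma=\sup_M\alpha(M)/(M^{1/4}+\sigma)$ is finite. If $M<N\le M_0$, then
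\[
 \alpha(N)^{3/5}\lesssim\eta(M_0)^{2/5}(N/M)^{1/20}\bigl(Y_\sigma(M^{1/4}+\sigma)\bigr)^{1/5}.
\]
Hence, for $M\le M_0$,
\[
 \alpha(M)\lesssim\eta(M_0)^2Y_\sigma(M^{1/4}+\sigma)+(M/M_0)^{1/2}.
\]
For small $M_0$ this implies $Y_\sigma\le\frac12Y_\sigma+C(M_0)$. Letting $\sigma\to0$, we get $\alpha(M)\lesssim\min\{M^{1/4},1\}$. The bounds for $\|P_Mu\|_5$ are now summable, so $f$ is bounded.

\emph{Step 2: the local bound.} The same Duhamel formula gives $\|P_{\le M}u(t)\|_\infty\le MB$ for all $M>0$, where $B=C\,\mathfrak Mf(t)$. As in the refined Sobolev inequality \cite{GMO}, Chebyshev's inequality yields
\[
 \|u(t)\|_4^4\lesssim\int_0^\infty\lambda\|P_{>\lambda/(2B)}u(t)\|_2^2\dd\lambda\lesssim B^2 .
\]
Split the integral defining $f$ at the height $\gamma\ell^{-1/2}$:
\[
 f\lesssim\gamma^{-1}\ell^{1/2}+\mathfrak Mf\,\Bigl(\int_{|u|\le\gamma\ell^{-1/2}}|u|^6\Bigr)^{1/2}.
\]
By compactness, the last integral tends to zero with $\gamma$, uniformly in $t$. The operator $\mathfrak M$ is bounded for the norm $\sup_{|I|=T}\|\cdot\|_{L^p(I)}$, uniformly in $T$. This norm of $f$ is finite by Step 1. We can therefore absorb the second term, and the lemma follows because $p/2=2-a$.
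\end{proof}

\begin{lemma}[Subtraction of a free wave]\label{lem:free}
We have $\liminf_{T\to\infty}\Gamma(T)>0$. Let $\theta>0$, let $T$ be sufficiently large, and let $|I_0|=T$. Then there are an interval $I\supset I_0$ of length $3T$ and a solution $l$ of the free equation such that $h=u-l\in C(I;H^1)$ and
\begin{gather*}
 \|\nabla l\|_2\le\theta,\qquad\sup_I\|h\|_2^2\lesssim_\theta\Gamma(T),\\
 \int_If\|l\|_\infty\dd t\lesssim\Gamma(T),\qquad\int_If\|\nabla l\|_\infty\dd t\lesssim\Gamma(T)^{1/2}.
\end{gather*}
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma(T)$. For $t>t_0$, (A1) and the dispersive estimate give
\[
 \|e^{i(t-t_0)\Delta}u(t_0)\|_\infty\lesssim\int_{-\infty}^{t_0}(t-s)^{-3/2}f(s)\dd s .
\]
Multiply by $f(t)$, integrate over $I=[t_0,t_0+3T]$, and average over $t_0\in[\inf I_0-2T,\inf I_0-T]$. For some interval $I^*$ of length $4T$, the result is bounded by a constant times
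\[
 \int_{I^*}\int_{-\infty}^t\frac{\min\{1,(t-s)/T\}}{(t-s)^{3/2}}f(s)f(t)\dd s\dd t\lesssim T^{-1/2}\int_{I^*}f\,\mathfrak Mf\dd t\lesssim\Gamma .
\]
The last step uses H\"older's inequality and Lemma~\ref{lem:f}. We can thus fix $t_0$ in this range with
\begin{equation}\label{eq:flux}
 \int_If(t)\|e^{i(t-t_0)\Delta}u(t_0)\|_\infty\dd t\lesssim\Gamma .
\end{equation}

For $0<\nu\le\infty$, let $l(t)=P_{\le\nu}e^{i(t-t_0)\Delta}u(t_0)$, where $P_{\le\infty}$ is the identity. Then $h=u-l$ solves $(i\partial_t+\Delta)h=-F(u)$, with $\|h(t_0)\|_2\lesssim\nu^{-1}$. Strichartz estimates give $h\in C(I;L^2)$. Since $\bar uF(u)$ is real,
\[
 \frac{\mathrm d}{\mathrm dt}\|h\|_2^2=2\Impart\int\bar lF(u)\dd x .
\]
By \eqref{eq:flux}, $\sup_I\|h\|_2^2\lesssim\nu^{-2}+\Gamma$.

First take $\nu=\infty$ and $I_0=[0,T]$. As $T\to\infty$, we have $t_0\to-\infty$, so $h(0)\rightharpoonup u(0)\ne0$ in $\Hone$. Hence $\liminf\Gamma(T)>0$.

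For a general $I_0$, take $\nu=\nu_0\Gamma^{-1/2}$. Because $\Gamma\gtrsim1$ and $\ell\le1$, a small fixed $\nu_0=\nu_0(\theta)\le1$ ensures $\|\nabla l\|_2\le\theta$. The remaining bounds follow from \eqref{eq:flux} and Bernstein's inequality.
\end{proof}

\subsection{The interaction Morawetz estimate}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
We first fix the parameters. Let $m$ be given by Proposition~\ref{prop:average} for $\delta=a\kappa/24$. Put $c_1=\min\{c_0,\delta\}$. Take $\theta$ and $R_\eps$ from Proposition~\ref{prop:static} with $\eps=c_1/4$. A radius $R\ge R_\eps$, independent of $T$, is chosen in Step 1.

For large $T$, pick $I_0$ of length $T$ with $\int_{I_0}\ell^{2-a}\ge Z(T)/2$. Let $I,l,h$ be given by Lemma~\ref{lem:free}, and write $\Gamma=\Gamma(T)$. The quantities $\Bcal,A,\Phi$ are formed with $h(t)$. By \eqref{eq:laws},
\begin{equation}\label{eq:hlaws}
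 \partial_t\rho+2\Div j=e_0,\qquad\partial_tj+\Div\bigl(\bP(h)-\pi\,\Id\bigr)=e_1,
\end{equation}
where
\[
 e_0=2\Impart(\bar lF(u)),\qquad e_1=2\Repart(\overline{F(u)}\nabla l),\qquad\pi=\tfrac23|u|^6-\Repart(\bar lF(u)).
\]
Lemma~\ref{lem:free} gives
\begin{equation}\label{eq:sizes}
 \sup_I\|\rho\|_1+\int_I\|e_0\|_1\dd t\lesssim\Gamma,\qquad\sup_I\|j\|_1+\int_I\|e_1\|_1\dd t\lesssim\Gamma^{1/2}.
\end{equation}

\emph{Step 1: the lower bound.} We have $|\nabla(\zeta H)|\lesssim R^{-1}w\mathbf 1_{|z|\ge R/4}$ and $|\zeta H|\lesssim1$. Recall also that $\Phi\gtrsim\ell^2$ and $\ell\le1$. From (A2) and \eqref{eq:hlaws},
\[
 |A'|\lesssim\frac\Phi{R\ell}+\frac{\Phi^{1/2}}R+\|e_0\|_1\lesssim\frac\Phi{R\ell^2}+\|e_0\|_1,
\]
with constants independent of $R$.

Partition $I$ into intervals $J$ with $m\le\tau(J)\le2m$, and let $\overline A$ be the mean of $A$ on $J$. By \eqref{eq:H}, $\overline A\ge\frac a{12}(\tr\overline A)\Id$. By Proposition~\ref{prop:average}, the matrix $\overline\bS(J)+\delta\,\Id$ is positive semidefinite, and its trace is at least $\kappa$. Therefore
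\[
 \overline A:\overline\bS(J)\ge\Bigl(\frac{a\kappa}{12}-\delta\Bigr)\tr\overline A=\delta\tr\overline A .
\]
Replacing $A$ by $\overline A$ on $J$ costs $O(|J|\int_J|A'|)$. Using \eqref{eq:window} and $|J|\le2m$, we get
\[
 \int_JA:\bS(u)\dd t\ge\delta\int_J\tr A\dd t-\frac{Ce^{Cm}}R\int_J\Phi\dd t-Cm\int_J\|e_0\|_1\dd t .
\]
Fix $R\ge R_\eps$ with $Ce^{Cm}/R\le c_1/4$. Summing over $J$ and applying Proposition~\ref{prop:static}, we obtain
\begin{equation}\label{eq:lower}
 \int_I\Bcal\dd t\ge\frac{c_1}2\int_I\Phi\dd t-C\Gamma\ge cZ(T)-C\Gamma .
\end{equation}

\emph{Step 2: the upper bound.} Constants may now depend on $R$. Let $\chi\ge0$ be a smooth radial cutoff equal to one on the unit ball. For $T>R$ put $X_T(z)=\chi(z/T)X(z)$. Since $\Delta w\le0$,
\begin{equation}\label{eq:XT}
 |X_T|\lesssim T^{a/4},\qquad|DX_T-H|\lesssim T^{-\beta},\qquad\Delta\Div X_T\le CT^{-\beta-2}.
\end{equation}
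Consider the action
\[
 \mathcal M(t)=\iint X_T(x-y)\cdot j(x)\rho(y)\dd x\dd y .
\]
By \eqref{eq:hlaws}, with all kernels evaluated at $x-y$,
\begin{align*}
 \mathcal M'={}&2\iint DX_T:\bigl[\rho(y)\Repart(\nabla h\otimes\nabla\bar h)(x)-j(x)\otimes j(y)\bigr]-\iint(\Div X_T)\,\pi(x)\rho(y)\\
 &-\frac12\iint(\Delta\Div X_T)\,\rho(x)\rho(y)+\iint X_T\cdot\bigl[e_1(x)\rho(y)+j(x)e_0(y)\bigr].
\end{align*}
To justify this at energy regularity, first mollify $X_T$. For the third term we use only the one-sided bound in \eqref{eq:XT}, which survives mollification. The other terms pass to the limit because $DX_T\in L^{3/2}\cap L^3$, $\rho\in L^1\cap L^3$ and $j\in L^1\cap L^{3/2}$.

Since $|u|^2-|h|^2\le2|u||l|$, we have $\pi\le\frac23|u|^4\rho+3|u|^5|l|$. By H\"older's and Hardy's inequalities,
\[
 \|w*\rho\|_\infty\lesssim\|h\|_2^{2-\beta}\|\nabla h\|_2^\beta\lesssim\Gamma^{1/2+a/8}.
\]
Together with \eqref{eq:sizes} and \eqref{eq:XT}, these bounds give
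\[
 2\Bcal\le\mathcal M'+C\Bigl(\Gamma^{1/2+a/8}f\|l\|_\infty+T^{-\beta}\Gamma+T^{-\beta-2}\Gamma^2+T^{a/4}\bigl(\Gamma\|e_1\|_1+\Gamma^{1/2}\|e_0\|_1\bigr)\Bigr).
\]
Also $|\mathcal M|\lesssim T^{a/4}\Gamma^{3/2}$. Integrate over $I$ and use $1\lesssim\Gamma\le T^{1/2}$. This yields
\begin{equation}\label{eq:upper}
 \int_I\Bcal\dd t\lesssim T^{a/4}\Gamma^{3/2}.
\end{equation}

\emph{Step 3: conclusion.} By \eqref{eq:Gamma}, \eqref{eq:lower} and \eqref{eq:upper},
\[
 T^{a/2}\Gamma^{2-a}=Z(T)\lesssim T^{a/4}\Gamma^{3/2}.
\]
Since $a<\frac12$ and $\Gamma\gtrsim1$, this is false for large $T$.
\end{proof}

\section{Compactness and the scattering criterion}\label{sec:compactness}

We use induction on energy \cite{KM} under a constraint, as in \cite{KV,DR}. The idea of finding an almost periodic solution among the weak limits of a bounded one is due to Duyckaerts, Kenig and Merle \cite{DKM}.

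Call $\Ccal\subset\Hone$ \emph{admissible} if it is weakly sequentially closed, invariant under symmetries, and contained in $\{\Lambda\le1\}$. The functional $\Lambda$ is weakly lower semicontinuous, as a supremum of the weakly continuous functionals given by $\varphi\in C_c^\infty$. Hence $\{\Lambda\le\Lambda_0\}$ is admissible for $\Lambda_0\le1$. By \eqref{eq:Lambda}, so is any closed ball about the origin of radius at most $\sqrt G$.

Let $L_\Ccal(E)$ be the supremum of $S_I(V)$ over all solutions $V$ on compact intervals $I$ with $E(V)\le E$ and $V(I)\subset\Ccal$.

\begin{lemma}\label{lem:PS}
Let $\Ccal$ be admissible, and suppose that $L_\Ccal(E)<\infty$ for all $E<E_*$. Let $u_n$ be solutions on compact intervals $I_n\ni0$, uniformly bounded in $L^\infty_t\Hone$, such that
\[
 E(u_n)\to E_*,\qquad S_{I_n\cap[0,\infty)}(u_n)\to\infty,\qquad S_{I_n\cap(-\infty,0]}(u_n)\to\infty .
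\]
Assume that every subsequential weak limit of $\Tcal_nu_n(t_n)$, with $t_n\in I_n$ and $\Tcal_n$ symmetries, belongs to $\Ccal$. Then, along a subsequence and up to symmetries, $u_n(0)$ converges in $\Hone$. The solution $V$ issued from the limit stays in $\Ccal$ and scatters in neither direction.
\end{lemma}

\begin{proof}
Apply \eqref{eq:profiles}. If $\sigma_n^j=0$, then $\phi^j\in\Ccal$. Otherwise $E(U^j)=\frac12\|\nabla\phi^j\|_2^2$. In both cases $E(U^j)\ge\frac13\|\nabla\phi^j\|_2^2$. The remainder has energy $\frac12\|\nabla w_n^J\|_2^2$ up to an error that vanishes as $n\to\infty$ and then $J\to\infty$. By the small data theory, some profile is nonzero.

Suppose that there are two nonzero profiles, or that there is one and the remainder does not tend to zero in $\Hone$. After passing to a subsequence, decoupling gives $E(U^j)\le E_*-\delta$ for all $j$ and some $\delta>0$. Put $L=L_\Ccal(E_*-\delta)$. For some $J_0$, the profiles with $j>J_0$ are small and scatter.

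Let $\theta_n$ be the largest time in $I_n\cap[0,\infty)$ such that $S_{[0,\theta_n]}(U_n^j)\le L+1$ for all $j\le J_0$. By \eqref{eq:approx}, $S_{[0,\theta_n]}(u_n)$ is bounded, so $\theta_n<\max I_n$ for large $n$. Along a subsequence, there is therefore a fixed $j$ with $S_{[0,\theta_n]}(U_n^j)=L+1$. In the time variable of $U^j$, the intervals $[0,\theta_n]$ converge along a further subsequence. Their limit has interior $I^*$, with $S_{I^*}(U^j)=L+1$.

Let $\widetilde u_n$ be $u_n$ written in the coordinates of $U^j$. By \eqref{eq:approx} and the orthogonality of the parameters, $\widetilde u_n\rightharpoonup U^j$ in $L^{10}_{t,x}$ on compact subintervals of $I^*$. The sequence $\widetilde u_n$ is bounded in $L^\infty_t\Hone$, and $\partial_t\widetilde u_n$ is bounded in $L^\infty_t\dot H^{-1}$. Hence $\widetilde u_n(s)\rightharpoonup U^j(s)$ in $\Hone$ for each $s\in I^*$. It follows that $U^j(I^*)\subset\Ccal$. But then $S_{I^*}(U^j)\le L$, a contradiction.

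Thus there is a single profile, and the remainder tends to zero in $\Hone$. If $\sigma_n^1\to\pm\infty$, the small data theory bounds the scattering size of $u_n$ in one direction, which is excluded. This proves the convergence.

By stability, $V$ scatters in neither direction. On each compact subinterval of its lifespan, the normalized $u_n$ converge to $V$ with bounded scattering size. Such a subinterval lies in the rescaled $I_n$ for large $n$. Hence $V$ takes values in $\Ccal$.
\end{proof}

\begin{proposition}\label{prop:finite}
If $\Ccal$ is admissible and $\Ccal\cap\Wcal=\emptyset$, then $L_\Ccal(E)<\infty$ for every $E$.
\end{proposition}

\begin{proof}
Otherwise let $E_*$ be the infimum of those $E$ for which $L_\Ccal(E)=\infty$. Since $E(v)\ge\frac13\|\nabla v\|_2^2$ on $\Ccal$, the small data theory gives $E_*>0$. There are solutions with values in $\Ccal$, energies tending to $E_*$, and scattering sizes tending to infinity. Translate them in time so that the scattering size is split equally.

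Lemma~\ref{lem:PS} produces a solution $V$ of energy $E_*$ that stays in $\Ccal$ and scatters in neither direction. Applying the lemma to arbitrary time translates of $V$ shows that $V$ is almost periodic. The closure of its normalized orbit lies in $\Ccal$. This contradicts Theorem~\ref{thm:rigidity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Part (i) is Proposition~\ref{prop:finite} for $\Ccal=\{\Lambda\le\Lambda_0\}$.

For (ii), note that $\Lambda(v)\le2$ implies $E(v)\ge\frac16\|\nabla v\|_2^2$. So $u$ is bounded in $\Hone$ near $T_+$. Let $\Omega$ be the set of all weak limits of $\Tcal_nu(t_n)$ with $t_n\to T_+$. It is invariant under symmetries and contained in $\{\Lambda\le1\}$. A diagonal argument shows that it is weakly closed. Hence $\Omega$ is admissible.

Suppose that $W\notin\Omega$. Then $L_\Omega$ is finite everywhere by Proposition~\ref{prop:finite}. Since $u$ does not scatter, there are times $t_n^-<t_n<t_n^+$ tending to $T_+$ with
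\[
 S_{[t_n^-,t_n]}(u)\ge n,\qquad S_{[t_n,t_n^+]}(u)\ge n .
\]
Lemma~\ref{lem:PS}, applied to $u(t_n+\cdot)$, gives a nonscattering solution in $\Omega$ with energy $E(u)$. This contradicts $L_\Omega(E(u))<\infty$.
\end{proof}

\section{Proof of the classification}\label{sec:classification}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $u$ does not scatter forward. By \eqref{eq:Lambda} and Theorem~\ref{thm:criterion}(ii), $\Tcal_nu(t_n)\rightharpoonup W$ for some $t_n\to T_+$. Since $\limsup\|\nabla u(t_n)\|_2\le\|\nabla W\|_2$, the convergence is strong. Therefore $E(u)=E(W)$.

If $\|\nabla u(t)\|_2\le\|\nabla W\|_2$ at some time, Proposition~\ref{prop:CW}(i) applies. As $\overline{W^-(-t)}$ scatters forward, $u$ lies in $\Wcal$ or is a symmetry transform of $W^-$.

Otherwise the hypothesis forces $\|\nabla u(t)\|_2^2\to G$ as $t\to T_+$. Energy conservation gives $\|u(t)\|_6^6\to G$, and $d_\Wcal(u(t))\to0$ by \eqref{eq:lions}. Proposition~\ref{prop:CW}(ii) then identifies $u$ as a symmetry transform of $W^+$.

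In each case $T_+=\infty$. The three alternatives are mutually exclusive, since $W^\pm$ are neither stationary nor forward scattering.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $u_n$ be solutions on compact intervals $I_n\ni0$ whose scattering sizes on both sides of $0$ tend to infinity. If
\[
 \limsup_n\sup_{I_n}\|\nabla u_n\|_2^2\le G,\qquad\limsup_nE(u_n)\le E(W),
\]
then $d_\Wcal(u_n(0))\to0$.
\end{lemma}

\begin{proof}
Let $\Ccal=\{\|\nabla v\|_2^2\le G\}$. A function in $\Ccal$ with energy at most $E<E(W)$ satisfies $\|\nabla v\|_2^2\le3E<G$. Thus $L_\Ccal(E)<\infty$ for $E<E(W)$, by Theorem~\ref{thm:criterion}(i).

Every subsequence has a further subsequence along which $E(u_n)$ converges and Lemma~\ref{lem:PS} applies. The limiting solution stays in $\Ccal$ and scatters in neither direction. It is not a transform of $W^+$, which lies outside $\Ccal$. Nor is it a transform of $W^-$, which scatters backward. By Theorem~\ref{thm:main}, it lies in $\Wcal$.
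\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beyond}]
Suppose that (i) fails for some $\delta$. Then there are forward nonscattering solutions $u_n$ with
\[
 \limsup_{t\to T_+}\|\nabla u_n(t)\|_2^2\le G+\frac1n,\qquad\limsup_{t\to T_+}d_\Wcal(u_n(t))>\delta .
\]
By \eqref{eq:L6}, $\limsup_{t\to T_+}\|u_n(t)\|_6^6\ge G$. Hence $E(u_n)\le E(W)+\frac1{2n}$. Choose $t_n$ with $d_\Wcal(u_n(t_n))>\delta$. If $t_n$ is late enough, it lies in a compact interval on which $\|\nabla u_n\|_2^2\le G+\frac2n$ and the scattering size on each side of $t_n$ exceeds $n$. This contradicts Lemma~\ref{lem:limit}.

Suppose that (ii) fails. Then there are solutions $u_n$ that scatter in neither direction, with $E(u_n)\le E(W)+\frac1n$ and $\|\nabla u_n(0)\|_2^2\le G-\delta$. Let $(s_n^-,s_n^+)$ be the largest interval containing $0$ on which $\|\nabla u_n\|_2^2<G$. We claim that $S_{[0,s_n^+)}(u_n)\to\infty$.

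Suppose instead that this quantity is bounded along a subsequence. Then $s_n^+$ lies in the lifespan of $u_n$, and $\|\nabla u_n(s_n^+)\|_2^2=G$. The energy bound and \eqref{eq:sobolev} give $\|u_n(s_n^+)\|_6^6\to G$. By \eqref{eq:lions}, $d_\Wcal(u_n(s_n^+))\to0$. Now apply stability on $[0,s_n^+]$, with $u_n$ as the reference solution and the nearby element of $\Wcal$ as perturbed data. We obtain $d_\Wcal(u_n(0))\to0$, which is incompatible with $\|\nabla u_n(0)\|_2^2\le G-\delta$. This proves the claim.

In the same way, $S_{(s_n^-,0]}(u_n)\to\infty$. Lemma~\ref{lem:limit}, applied on large compact subintervals, now gives $d_\Wcal(u_n(0))\to0$. This is the same contradiction.
\end{proof}

\end{document}
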